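# Dynamic connectivity in O(log³ n) worst-case time and optimal space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gibb, Kapron, King and Thorn (2015) gave a Monte Carlo data structure for fully dynamic connectivity with O(log⁴ n) worst-case update time, O(log n/log log n) query time and O(n log² n) words of space. We reduce the worst-case update time to O(log³ n), with the same query time and space. Our per-query error bound holds for update sequences of any length. In the same space, we also obtain expected amortized update time O(log² n log log n) for connectivity and O(log² n (log log n)²) for 2-edge connectivity. The main idea is to replace the nested Borůvka forests of earlier work by a chain of forests that are compared only by size.

## 1. Introduction

A simple undirected graph G on V = {1,…,n} starts empty. An update inserts an absent edge or deletes a present edge, and a query asks whether two vertices are connected. We write m for the current number of edges.

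We use a word RAM with Θ(log n)-bit words. The update sequence is fixed independently of the algorithm's random bits. Throughout, log has base 2 and n exceeds a sufficiently large constant.

### Previous results

Kapron, King and Mountjoy [KKM13] obtained the first polylogarithmic worst-case update time, O(log⁵ n). Gibb, Kapron, King and Thorn [GKKT15] improved this to O(log⁴ n), using O(n log² n) words for polynomially long update sequences. Wang [Wan15] obtained O(log³ n) per insertion and O(log⁴ n) per deletion.

To my knowledge, O(log⁴ n) has remained the best worst-case bound, even with unrestricted space. It has also remained the best bound in O(n log² n) words, even with amortization. De Man et al. [DG+26] describe [GKKT15] as the best known sketch-based algorithm. They reduce its space on sparse graphs, with O(log⁴ n) amortized update time.

Algorithms that store the whole graph offer other guarantees. They achieve O(log² n) deterministic amortized time [HLT01] and O(log n (log log n)²) expected amortized time [HH+23]. They also achieve polylogarithmic worst-case time against adaptive adversaries, in expectation [MP25] and with high probability [MPY26].

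### New results

**Theorem 1.** For every constant c ≥ 1 there is a randomized data structure with the following properties.

1. On every execution it takes **O(log³ n) time per update** and O(log n/log log n) time per query. It uses O(n log² n) words and is initialized in O(n log² n) time.
2. It answers queries from an explicitly maintained forest. For every update sequence, of any length, and every τ, this forest is a spanning forest of G after update τ with probability at least 1 − n^(−c).
3. With O(m) additional words, the forest is always a subgraph of G, so every answer "yes" is correct.

Increasing c and taking a union bound shows that, with high probability, all answers in a polynomially long sequence are correct. This also holds if the adversary sees the query answers: until the first wrong answer, it produces the sequence it would produce against a correct algorithm. Theorem 1 therefore strictly strengthens the main theorem of [GKKT15]. As in that paper, the updates may not depend on the forest itself.

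The space is optimal for maintaining a spanning forest, since Nelson and Yu [NY19] proved that Ω(n log³ n) bits are necessary.

**Theorem 2.** For polynomially long update sequences, connectivity can be maintained in O(n log² n) words with **O(log² n log log n) expected amortized update time** and O(log n/log log n) query time. With high probability all answers are correct.

Section 7 applies these results to k-edge-connectivity certificates. It also reduces the O(log⁶ n) amortized bound of [GKKT15] for 2-edge connectivity to O(log² n (log log n)²) in expectation.

### The idea

Following [AGM12, KKM13, GKKT15], we use O(log n) tiers, each of which performs one Borůvka step with its own cut sketch. The earlier dynamic algorithms keep the forests of the tiers nested. One update can produce a new edge in every tier, and each new edge must be linked in all later tiers. This takes O(log² n) links and cuts, at O(log² n) time each.

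We require neither the forests nor their vertex partitions to be nested. Each forest only tries to have *as many edges* as the output of the preceding Borůvka step. If it has fewer, the matroid exchange property supplies an edge to add, and we show how to find that edge quickly.

Each forest makes only O(1) changes per update, so it may fall behind. A quadratic potential shows that, summed over time, the loss from falling behind is smaller than the gain from one Borůvka step.

## 2. Standard tools

For S ⊆ V, let ∂S be the set of edges of G with exactly one endpoint in S. Let rk(G) be n minus the number of components of G.

A *forest* is any acyclic set of vertex pairs, not necessarily contained in G. Isolated vertices count as trees, so a forest F has n − |F| trees. It is a spanning forest of G exactly when F ⊆ G and |F| ≥ rk(G). The *leader* of a tree is its smallest vertex.

### Euler-tour trees [HK99, Tar97]

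A tree is represented by a closed walk containing a loop (v,v) for each vertex and both arcs of each edge. The walk is stored at the leaves of a 2–3 tree. A link or cut consists of O(1) splits and concatenations and modifies O(log n) nodes.

By storing counts and minima at the nodes, we can do each of the following in O(log n) worst-case time:

- link or cut an edge;
- find the leader of a vertex's tree;
- convert between an element of a tour and its position;
- mark or unmark a vertex, count the marks in a tree, or find the jth mark.

If the vertices carry s-word vectors, we can also maintain their XOR over each tree, in O(s log n) time per operation and O(sn) words. A version with degree Θ(log n) uses O(n) words and answers connectivity queries in O(log n/log log n) time, with O(log² n) time per link or cut.

### Hash functions

We use two families on b-bit keys, with b = O(log n). Their members occupy O(1) words and are evaluated in O(1) time.

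- *Pairwise independent functions* with uniform b-bit values [Die96].
- *Odd hash functions* σ with values in {0,1} [Tho18]. For every fixed nonempty set S of keys, ⊕_{x∈S} σ(x) = 1 with probability at least 1/8.

### The cut sketch

This is a variant of the sketches in [AGM12, KKM13, GKKT15]. Identify the pair {u,v}, where u < v, with the nonzero integer (u−1)n + v. Put b = ⌈log(4n²)⌉. Fix an error parameter ε = n^(−Θ(1)), and let r be a sufficiently large multiple of log n.

A *seed* consists of a pairwise independent function h and odd hash functions σ₁,…,σ_r, all chosen independently. Define

φ(e) = (σ₁(e),…,σ_r(e)),  depth(e) = max{ i ≤ b : h(e) < 2^(b−i) }.

Thus Pr[depth(e) ≥ i] = 2^(−i) for 0 ≤ i ≤ b.

For a set C of pairs, let C_i = {e ∈ C : depth(e) ≥ i}. The sketch sk(C) has the entries

( ⊕_{e∈C_i} e, ⊕_{e∈C_i} φ(e) ),  i = 0,…,b.

It occupies O(log n) words, and sk(C △ C′) = sk(C) ⊕ sk(C′).

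To *decode* a sketch, find its last nonzero entry (x,y). Return x if it names a pair and y = φ(x). In all other cases return nothing. This takes O(log n) time.

**Lemma 3.** Fix C independently of the seed.

(a) If C is nonempty, decoding returns an element of C with probability at least 3/16.

(b) Decoding returns a pair outside C with probability at most ε.

*Proof.* (a) Choose i ≤ b such that μ = |C|/2^i lies in (1/4, 1/2]. By pairwise independence,

Pr[|C_i| = 1] ≥ Σ_{e∈C} ( Pr[e ∈ C_i] − Σ_{f∈C∖{e}} Pr[e,f ∈ C_i] ) ≥ μ − μ² ≥ 3/16.

If C_i = {e}, every later set is {e} or empty. The last nonzero entry is then (e, φ(e)).

(b) Fix h. This fixes each C_i and the first coordinate x_i of entry i. If x_i ∉ C is returned, then φ has XOR zero over the nonempty set C_i ∪ {x_i}. The probability that this happens for some i is at most (b+1)(7/8)^r ≤ ε. ∎

## 3. Two subroutines

### One Borůvka step

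Fix a seed and a forest F. For a tree T of F, decode sk(∂T). If the result is a pair with exactly one endpoint in T, call it the *proposal* of T. Otherwise T has no proposal.

Let Q be the multigraph consisting of F and all proposals. A pair proposed by two trees appears twice.

**Lemma 4.** Under updates to G and links and cuts in F, we can maintain a spanning forest A of Q in O(n log n) words. Each operation takes O(log² n) worst-case time and causes O(1) links and cuts in A. An update of an edge e of G takes only O((1 + depth(e)) log n) time.

*Proof.* Keep F in Euler-tour trees, with the vector sk(∂{v}) at vertex v. Edges inside a tree T cancel, so the XOR over T is sk(∂T). To update an edge e of G, XOR the 1 + depth(e) nonzero entries of sk({e}) into the leaves of its endpoints and all their ancestors.

Store each proposal at the leader of its tree. An operation can change the vertex set or boundary only of trees containing an endpoint of the edge involved. We withdraw the proposals of these trees, perform the operation, and add the proposals of the resulting trees. This takes at most two decodings and O(1) edge changes in Q.

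At every moment of this process, each tree owns at most one proposal, and that proposal is incident to it. A component of Q with v vertices and j trees therefore has at most (v − j) + j = v edges. So each component has at most one edge outside A, which we call its *spare* edge.

Keep A in separate Euler-tour trees without sketches. Store each spare edge at one of its endpoints, and mark that endpoint. Changes to Q are handled as follows.

- An inserted edge is linked in A if it joins two trees of A. Otherwise it becomes spare.
- A deleted spare edge is discarded.
- To delete an edge of A, first look up the spare edge of its component. Then cut the deleted edge. If the spare edge exists and joins the two parts, move it into A.

Each case takes O(log n) time, makes at most two changes to A, and leaves A a spanning forest of Q. ∎

### Finding an exchange edge

**Lemma 5.** Let A and F be arbitrary forests on V that undergo links and cuts. There is a deterministic O(n)-word structure that processes each change in O(log n) time. Whenever |A| > |F|, it finds an edge of A joining two different trees of F in O(log² n) time. Both time bounds are worst-case.

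*Proof.* Keep both forests in Euler-tour trees. In A, mark the leaders of the trees of F. Keep a balanced search tree of those trees of A that contain at least two marks, keyed by their own leaders. A link or cut affects O(1) marks and O(1) trees, so all of this can be maintained in O(log n) time.

If |A| > |F|, there are more marks than trees of A. Some tree of A therefore contains two marks, and these two vertices lie in different trees of F.

Let x_p be the head of the pth element in the tour of this tree of A. The two marked loops give positions p < q such that x_p and x_q lie in different trees of F. If q > p + 1, consider the middle position. Its vertex lies in a different F-tree from at least one of x_p and x_q. We can therefore halve the interval and keep the property.

After O(log n) steps of O(log n) time each, we have q = p + 1. The qth element of the tour is then the arc (x_p, x_q), which gives the required edge. ∎

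## 4. The algorithm

Set

R = 80,  L = ⌈31 ln(2n^(c+2))⌉,  ε = 1/(2n^(c+2)L²).

We maintain forests F₀,…,F_L, all initially empty. The forest F₀ stays empty. We also keep the following.

- For each ℓ < L, an instance of Lemma 4 for G and F_ℓ, with an independent seed ρ_ℓ. Its output forest is A_ℓ.
- For each ℓ ≥ 1, an instance of Lemma 5 for A_{ℓ−1} and F_ℓ. It is told of every change to these two forests.
- For each F_ℓ, a search tree of its edges and a doubly linked list of them, ordered by when they were last linked.

Queries are answered from a copy of F_L in Euler-tour trees of degree Θ(log n).

**Update of an edge e.** For ℓ = 0, 1, …, L in this order, perform the steps below. Skip steps 1–3 when ℓ = 0, and skip step 4 when ℓ = L.

1. If the update is a deletion and e ∈ F_ℓ, cut e from F_ℓ.
2. If F_ℓ is nonempty, cut its oldest edge.
3. Repeat R times: if |F_ℓ| < |A_{ℓ−1}|, use Lemma 5 to find an edge of A_{ℓ−1} joining two trees of F_ℓ, and link it in F_ℓ.
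4. Pass the update of G and the changes just made in F_ℓ to the instance of Lemma 4, which updates A_ℓ.

Step 2 is needed only for superpolynomially long sequences. It ensures that a wrongly decoded edge eventually disappears.

**Time and space.** In each tier there are at most R + 2 changes to F_ℓ and at most R searches for an exchange edge. These cause O(R) changes to A_ℓ. The number of changes does not grow from tier to tier, because the next forest again makes at most R + 2 changes.

A tier thus takes O(log² n) time and O(n log n) words. Summing over the O(log n) tiers proves part 1 of Theorem 1. These bounds do not depend on any decoding being correct.

## 5. Correctness

Write G_t, F_ℓ(t) and A_ℓ(t) for the states after update t. Information passes only from a tier to later tiers, and all choices other than the seeds are deterministic. This gives the following property.

> **Independence.** For a fixed update sequence, the entire history of F_ℓ is determined by ρ₀,…,ρ_{ℓ−1}. In particular, it is independent of ρ_ℓ.

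Fix a time τ. We show separately that, with high probability, |F_L(τ)| ≥ rk(G_τ) and F_L(τ) ⊆ G_τ.

### The last forest is large enough

Define the *deficiencies*

d_ℓ(t) = max{0, rk(G_t) − |F_ℓ(t)|},

a_ℓ(t) = max{0, rk(G_t) − |A_ℓ(t)|}.

They are integers between 0 and n − 1, and they vanish at t = 0. The next two lemmas do not assume that the forests are subgraphs of G_t.

**Lemma 6.** For all t and all ℓ < L, we have E[a_ℓ(t)] ≤ (15/16) E[d_ℓ(t)].

*Proof.* Condition on ρ₀,…,ρ_{ℓ−1}. This fixes F = F_ℓ(t) and d = d_ℓ(t).

A tree of F with empty boundary is a union of components of G_t. There are at most n − rk(G_t) such trees. Since F has n − |F| trees, at least d of them have nonempty boundary.

Fix d of these trees, and let Y ≤ d be the number of them that make a proposal. By independence and Lemma 3(a), each does so with probability at least 1/8. Hence E[Y] ≥ d/8.

Every proposing tree lies in a component of Q that contains at least two trees of F. A component containing j ≥ 2 trees contributes j − 1 ≥ j/2 to |A_ℓ(t)| − |F|, and the other components contribute zero. Thus |A_ℓ(t)| ≥ |F| + Y/2, which gives a_ℓ(t) ≤ d − Y/2. Taking expectations proves the lemma. ∎

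The next lemma bounds the loss caused by allowing only R links per update. For 1 ≤ t ≤ τ, put

w_t = (1 − 1/n)^(τ−t).

**Lemma 7.** On every execution and for every ℓ < L,

Σ_{t=1}^{τ} w_t d_{ℓ+1}(t) ≤ (32/31) Σ_{t=1}^{τ} w_t a_ℓ(t).

*Proof.* Write x_t = d_{ℓ+1}(t) and y_t = a_ℓ(t). Consider how rk(G) − |F_{ℓ+1}| changes during one update.

The graph update and step 1 together raise it by at most 1. Indeed, an insertion raises the rank by at most 1 and causes no cut in step 1, while a deletion does not raise the rank and causes at most one such cut. Step 2 raises the quantity by at most 1 more, and each link lowers it by 1. Hence

x_t − x_{t−1} ≤ 2.  (1)

Suppose that x_t > y_t. Then x_t > 0 and |F_{ℓ+1}(t)| < |A_ℓ(t)|, so step 3 made all R links. Hence

x_t − x_{t−1} ≤ 2 − R  whenever x_t > y_t.  (2)

We always have x_t² − x_{t−1}² ≤ 2x_t(x_t − x_{t−1}). If x_t ≤ y_t, the right side is at most 4x_t by (1). Otherwise it is at most (4 − 2R)x_t by (2). In both cases,

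x_t² − x_{t−1}² ≤ (4 − 2R)x_t + 2R y_t.  (3)

Now w_{t+1} − w_t = w_t/(n−1), x_t ≤ n − 1 and x₀ = 0. Summation by parts therefore gives

Σ_{t=1}^{τ} w_t(x_t² − x_{t−1}²) = x_τ² − Σ_{t=1}^{τ−1} w_t x_t²/(n−1) ≥ −Σ_{t=1}^{τ} w_t x_t.

Multiplying (3) by w_t and summing, we obtain

(2R − 5) Σ w_t x_t ≤ 2R Σ w_t y_t.

Finally, 2R/(2R − 5) = 160/155 = 32/31. ∎

Let Ψ_ℓ = Σ_{t=1}^{τ} w_t d_ℓ(t). By Lemmas 6 and 7,

E[Ψ_{ℓ+1}] ≤ (32/31)(15/16) E[Ψ_ℓ] = (30/31) E[Ψ_ℓ].

This uses only linearity of expectation, so no independence between different times is needed.

The weights sum to at most n, so Ψ₀ ≤ n². Also d_L(τ) ≤ Ψ_L, because w_τ = 1. Markov's inequality gives

Pr[ |F_L(τ)| < rk(G_τ) ] ≤ E[Ψ_L] ≤ n² exp(−L/31) ≤ n^(−c)/2.  (4)

### The last forest contains only real edges

By a *proposal at time s* we mean a proposal of a tree of some F_ℓ(s), with respect to G_s and ρ_ℓ.

**Lemma 8.** Every f ∈ F_L(τ) is a proposal at some time s with τ − nL < s ≤ τ, such that no update in (s, τ] deletes f.

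*Proof.* Suppose that f ∈ F_ℓ(t) with ℓ ≥ 1. Let s ≤ t be the last update that linked f in F_ℓ.

When f was linked, at most n − 2 edges of F_ℓ were older. Step 2 removes the oldest edge in every later update, so s > t − n. By step 1 and the choice of s, no update in (s, t] deletes f.

Moreover, f ∈ A_{ℓ−1}(s). So f is either a proposal at time s or an edge of F_{ℓ−1}(s). In the second case, repeat the argument with ℓ − 1 and s. Since F₀ is empty, we reach a proposal within L rounds. ∎

By Lemma 8, F_L(τ) ⊆ G_τ holds provided that every proposal at every time s in this window belongs to G_s. There are at most nL such times, L tiers, and n trees per tier. By independence and Lemma 3(b),

Pr[ F_L(τ) ⊄ G_τ ] ≤ n²L²ε = n^(−c)/2.  (5)

Inequalities (4) and (5) prove part 2 of Theorem 1.

For part 3, store the edges of G in a balanced search tree and reject decoded pairs that are not in G. A proposal still depends only on the seed, the tree's vertex set and its boundary. Lemmas 4 and 6 are therefore unaffected, and Lemma 8 now gives F_L ⊆ G on every execution. This completes the proof of Theorem 1. ∎

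## 6. Faster amortized updates

We now prove Theorem 2. Links and cuts in the forests F_ℓ are the expensive operations, so we make them rare. We buffer insertions, and we ensure that well-connected edges are unlikely to be proposed. Using sampling to obtain a certificate that few deletions touch is in the spirit of Thorup's decremental algorithm [Tho99].

### Two modifications

**First, omit step 2.** The proofs of Lemmas 6 and 7 remain valid. Lemma 8 holds without the lower bound on s. As the sequence is polynomially long, we can take the union bound in (5) over the whole history after increasing c.

**Second, filter the proposals.** Let I = ⌈2 log log n⌉. Add to each seed pairwise independent functions g₁,…,g_r and odd hash functions σ′₁,…,σ′_r, all chosen independently. For 0 ≤ i ≤ I and 1 ≤ j ≤ r, append to sk(C) the bit

⊕ { σ′_j(e) : e ∈ C, g_j(e) < 2^(b−i−5) }.

The sketch remains linear and grows by O(log log n) words.

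Say that C *passes test i* if at most r/32 of its r bits with index i equal 1. For fixed C and i, these bits are independent. We need two facts.

(T1) *If |C| ≤ 2^(i−1), then C passes test i with probability at least 2/3.* By a union bound, each bit is 1 with probability at most 1/64. The claim follows from Hoeffding's inequality.

(T2) *If |C| ≥ 2^(i+6), then C passes test i with probability at most ε.* The number of elements selected by g_j has mean at least 2 and variance at most its mean. By Chebyshev's inequality, it is positive with probability at least 1/2. So each bit is 1 with probability at least 1/16. Hoeffding's inequality bounds the probability of passing by exp(−2r/32²) ≤ ε.

A decoded pair e is now accepted only if depth(e) > I or C passes test depth(e).

Consider the event used to prove Lemma 3(a). It depends only on h, and on it the decoded edge e satisfies |C| ≤ 2^(depth(e)−1). By (T1), a tree with nonempty boundary still makes a proposal with probability at least (3/16)(2/3) = 1/8. This is all that Lemma 6 uses.

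Call the modified structure the *inner structure*. With high probability, its forest F_L is a spanning forest of its input graph at all times. Its running time has two parts.

- Each link or cut in a forest F_ℓ costs O(log² n), including the search for the edge.
- The remaining work for an update of e costs O((1 + depth(e) + I) log n) per tier, by the proof of Lemma 4. Since E[depth(e)] ≤ 1, this is O(log² n log log n) in expectation over all tiers.

### Phases

Divide the updates into phases of N = ⌈n log² n⌉ updates. Keep a search tree B of the edges that were inserted in the current phase and are still present. The inner structure holds the graph D = G ∖ B.

An insertion goes into B. A deletion is applied to B if the edge is there, and to the inner structure otherwise. Between phases, move the edges of B into the inner structure one at a time.

The inner update sequence is determined by the outer one and is no longer than it. During a phase, D only loses edges.

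Maintain F_L ∪ B in the deterministic structure of [HLT01], and answer queries there. On a graph with m′ edges, that structure uses O(m′ + n log n) words, O(log² n) amortized update time and O(log n/log log n) query time.

When F_L is a spanning forest of D, the graphs F_L ∪ B and G have the same components. The total space is O(n log² n) words. It remains to count links and cuts.

### Few deletions touch a forest

Call a deletion from D a *hit* if the edge belongs to some F_ℓ just before it is deleted.

**Lemma 9.** The expected number of hits in a phase is O(nL log log n).

*Proof.* At most nL edges lie in the forests at the start of the phase. Any other edge that is hit was a proposal at some time in the phase before its deletion. To see this, consider the first time in the phase that it is linked in any forest.

For the analysis only, we use a forest decomposition as in [NI92]. Take the edges deleted from D during the phase, in reverse order of deletion. Place each in the first of the forests J₁, J₂, … in which it closes no cycle. Let j(e) be the index of the forest that receives e. It does not depend on the seeds.

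At most n edges receive any one index, and there are at most N edges in all. Hence

Σ_e 1/j(e) ≤ n Σ_{j=1}^{⌈N/n⌉} 1/j = O(n log log n).  (6)

The endpoints of e are joined in each of J₁,…,J_{j(e)−1} by edges that are deleted after e. They are also joined by e itself. So from the start of the phase until e is deleted, every cut of D separating its endpoints has at least j(e) edges.

Fix e and a tier, and let i = depth(e) in that tier. If e is proposed there during this period, one of the following events occurs.

- We have i > I. This has probability at most 1/log² n.
- We have 2^(i+6) > j(e). This has probability at most 64/j(e).
- For some i′ ≤ I and some time in the period, a tree containing an endpoint of e has a boundary of at least 2^(i′+6) edges that passes test i′.

The boundaries in the third event are independent of the tier's seed. By (T2), that event has probability at most 2N(I+1)ε ≤ 1/log² n.

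Summing over the tiers and the deleted edges, and using (6), the expected number of hits is at most

nL + L Σ_e ( 64/j(e) + 2/log² n ) = O(nL log log n). ∎

Without step 2, only hits cause cuts, and each hit causes at most L of them. Over the whole execution, the number of links exceeds the number of cuts by at most nL. The expected cost of links and cuts, averaged over the phases, is therefore

O(nL log log n) · L · O(log² n) = O(N log² n log log n).

This bound also covers passing the changes of F_L to the structure of [HLT01]. The inner structure is idle during the first phase, so a final incomplete phase can be charged to its predecessor. All other work is O(log² n log log n) per update, amortized and in expectation. This proves Theorem 2. ∎

## 7. Certificates and 2-edge connectivity

A *k-certificate* of G is a subgraph that contains at least min{k, |∂S|} edges of every cut ∂S.

**Corollary 10.** For polynomially long update sequences, the following can be maintained, correctly at all times with high probability.

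(a) For k ≤ n, a k-certificate with at most k(n−1) edges, in O(k log³ n) worst-case update time and O(kn log² n) words. It changes by at most two edges per update.

(b) 2-edge connectivity, in O(n log² n) words, with O(log² n (log log n)²) expected amortized update time and O(log n/log log n) query time.

*Proof.* (a) Add one more forest F\* to the structure of Theorem 1. After an update, cut the deleted edge from F\* if it is there. Then, if |F\*| < |F_L|, link one edge of F_L using Lemma 5.

As long as F_L has always been a spanning forest, induction shows that F\* is one too. An insertion then adds at most the inserted edge to F\*. A deletion changes F\* only if the edge was in it, and then adds at most one replacement.

We use the standard certificate [NI92]. Run k independent copies on graphs G¹ = G, G², …, G^k, where G^(j+1) = G^j ∖ F\*_j. Let U be the union of the k forests F\*_j. If an edge of a cut lies outside U, it belongs to every G^j, so each forest crosses that cut. Thus U is a k-certificate.

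Copy j forwards at most one update to copy j + 1:

- An insertion is forwarded unless the edge enters F\*_j.
- A deletion of an edge outside F\*_j is forwarded.
- For a deletion of an edge of F\*_j, the deletion of its replacement is forwarded, if there is one.

This gives the time bound. Condition on any seeds for which the first j copies are always correct. Copy j + 1 then receives a fixed valid sequence, so Theorem 1 applies to it. A union bound gives the correctness of all copies.

Finally, U = G ∖ G^(k+1), and each of these two graphs changes by at most one edge per update.

(b) Use the phases of Section 6. Maintain a 2-certificate U of D as in (a), using two copies of the inner structure. Within a phase, each copy receives only deletions, and at most N of them. The analysis of Section 6 therefore applies to both copies.

If the first copy fails, the second may receive invalid updates. Its sketches treat every update as a toggle, so it still takes O(log³ n) time per update. This event therefore contributes negligibly to the expected time.

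The graph U ∪ B is a 2-certificate of G. It has O(n log² n) edges and undergoes O(1) amortized changes per update. Maintain it in the deterministic structure of Holm, Rotenberg and Thorup [HRT18]. That structure uses linear space and O(log² n (log log n)²) amortized update time, and answers 2-edge-connectivity queries in O(log n/log log n) time. ∎

## References

- [AGM12] K. J. Ahn, S. Guha, A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.
- [DG+26] Q. De Man, G. Gill, M. A. Bender, L. Dhulipala, D. Tench. Hybrid sketching methods for dynamic connectivity on sparse graphs. arXiv:2605.15173.
- [Die96] M. Dietzfelbinger. Universal hashing and k-wise independent random variables via integer arithmetic without primes. STACS 1996.
- [GKKT15] D. Gibb, B. Kapron, V. King, N. Thorn. Dynamic graph connectivity with improved worst case update time and sublinear space. arXiv:1509.06464.
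- [HH+23] S.-E. Huang, D. Huang, T. Kopelowitz, S. Pettie, M. Thorup. Fully dynamic connectivity in O(log n (log log n)²) amortized expected time. TheoretiCS, 2023.
- [HK99] M. R. Henzinger, V. King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. J. ACM, 1999.
- [HLT01] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. J. ACM, 2001.
- [HRT18] J. Holm, E. Rotenberg, M. Thorup. Dynamic bridge-finding in Õ(log² n) amortized time. SODA 2018.
- [KKM13] B. Kapron, V. King, B. Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. SODA 2013.
- [MP25] S. Meierhans, M. Probst Gutenberg. Dynamic connectivity with expected polylogarithmic worst-case update time. arXiv:2510.08297.
- [MPY26] S. Meierhans, M. Probst Gutenberg, Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. arXiv:2610.00491.
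- [NI92] H. Nagamochi, T. Ibaraki. A linear-time algorithm for finding a sparse k-connected spanning subgraph of a k-connected graph. Algorithmica, 1992.
- [NY19] J. Nelson, H. Yu. Optimal lower bounds for distributed and streaming spanning forest computation. SODA 2019.
- [Tar97] R. E. Tarjan. Dynamic trees as search trees via Euler tours, applied to the network simplex algorithm. Math. Programming, 1997.
- [Tho99] M. Thorup. Decremental dynamic connectivity. J. Algorithms, 1999.
- [Tho18] M. Thorup. Sample(x) = (a\*x <= t) is a distinguisher with probability 1/8. SIAM J. Comput., 2018.
- [Wan15] Z. Wang. An improved randomized data structure for dynamic graph connectivity. arXiv:1510.04590.
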